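\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tq}{\widetilde{q}}
\newcommand{\tm}{\widetilde{m}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ind}{ind}
\allowdisplaybreaks

\begin{document}

\title{Spectral Determinant of Quantum Curve and $q$-Painlev\'e Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{39A13; 34M55; 47A53; 47B39}

\begin{abstract}
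Bonelli, Grassi and Tanzini conjectured that spectral determinants of quantum curves are tau functions of $q$-Painlev\'e equations. We treat the quantum curve of an arbitrary lattice polygon for every $\hbar>0$. We continue its spectral determinant meromorphically in the parameters, and we prove that it satisfies the Hirota--Miwa equation with an explicit quasi-periodicity. It follows that the spectral determinant of the $q$-Heun equation with $|q|=1$ is a tau function of the $q$-Painlev\'e~VI equation for the modular dual of $q$. We also prove the equation conjectured for local $\mathbb{P}^1\times\mathbb{P}^1$.
\end{abstract}

\maketitle

\section{Introduction}

The $q$-Heun equation goes back to Hahn \cite{Hahn}, and it reappeared in \cite{Tak} as a degeneration of the Ruijsenaars--van Diejen operator. It is written as
\begin{multline}
\big(X-h_1q^{1/2}\big)\big(X-h_2q^{1/2}\big)g(X/q)+l_3l_4\big(X-l_1q^{-1/2}\big)\big(X-l_2q^{-1/2}\big)g(qX)\\
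-\big\{(l_3+l_4)X^2+EX+(l_1l_2l_3l_4h_1h_2)^{1/2}\big(h_3^{1/2}+h_3^{-1/2}\big)\big\}g(X)=0.\label{eq:Heun}
\end{multline}
Its nonlinear counterpart is the $q$-Painlev\'e VI equation of Jimbo and Sakai \cite{JS},
\begin{equation}
\frac{y\overline{y}}{a_3a_4}=\frac{(\overline{z}-tb_1)(\overline{z}-tb_2)}{(\overline{z}-b_3)(\overline{z}-b_4)},\qquad
\frac{z\overline{z}}{b_3b_4}=\frac{(y-ta_1)(y-ta_2)}{(y-a_3)(y-a_4)},\label{eq:PVI}
\end{equation}
where the bar stands for $t\mapsto qt$ and $b_1b_2a_3a_4=qa_1a_2b_3b_4$. Sasaki, Takagi and Takemura obtained equation~\eqref{eq:Heun} by specializing the linear problem of equation~\eqref{eq:PVI} \cite{STT1}. By means of the $q$-middle convolution, they turned a Weyl group symmetry of equation~\eqref{eq:PVI} into an integral transformation of equation~\eqref{eq:Heun} \cite{STT}. These results hold for each value of the accessory parameter $E$. It is natural to ask whether the $q$-Painlev\'e equation also governs the eigenvalue problem for $E$.

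We recall this eigenvalue problem in the case $|q|=1$. Set $X=e^x$, $q=e^{\ii\hbar}$ with $\hbar>0$, and $\hat p=-\ii\hbar\,\mathrm{d}/\mathrm{d}x$. After division by $X$, equation~\eqref{eq:Heun} takes the form
\[
(O_0+\kappa)\psi=0,\qquad O_0=\sum_{v}c_v\,e^{v_1x+v_2\hat p},
\]
where $v$ runs over the lattice points on the boundary of the square $[-1,1]^2$ and $\kappa$ is proportional to $E$. The operator obtained by replacing the square with any lattice polygon is called a quantum curve. For positive coefficients, $O_0^{-1}$ is of trace class (see \cite{KM,LST} for the basic examples). Hence the spectral determinant
\[
\Xi(\kappa)=\det\big(1+\kappa O_0^{-1}\big)=\prod_n\Big(1+\frac{\kappa}{E_n}\Big)
\]
is an entire function, where the $E_n$ are the eigenvalues of $O_0$. Grassi, Hatsuda and Mari\~no \cite{GHM} conjectured an expression of $\Xi$ in terms of topological strings.

Motivated by this, Bonelli, Grassi and Tanzini \cite{BGT} conjectured that $\Xi$ is, up to a factor independent of $\kappa$, a tau function of a $q$-Painlev\'e equation whose base is the modular dual
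\[
\tq=e^{4\pi^2\ii/\hbar}.
\]
Their main example is the operator $e^x+e^{-x}+e^{\hat p}+e^se^{-\hat p}$ of local $\mathbb{P}^1\times\mathbb{P}^1$. For its spectral determinant $D(s,\kappa)$ the conjecture reads
\begin{equation}
\big(1+e^{\pi s/\hbar}\big)D(s+2\pi\ii,\kappa)D(s-2\pi\ii,\kappa)=D(s,\kappa)^2+e^{\pi s/\hbar}D(s,-\kappa)^2.\label{eq:BGT}
\end{equation}
Related functional equations had been conjectured in \cite{GHM2}. The case of the square and of $q$-Painlev\'e~VI was studied through a Chern--Simons matrix model in \cite{BGKNT,MN}, and $q$-difference systems for other polygons were proposed in \cite{BGM}. As far as we know, the evidence has consisted of checks at low orders in $\kappa$ or for special parameters, and of proofs in limits where the equation becomes differential \cite{BGT2,GGH}. A different Fredholm determinant for $q$-Painlev\'e VI, attached to its Riemann--Hilbert problem, was given by Desiraju and Roffelsen \cite{DR}.

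In this paper we prove the bilinear equations for every polygon and every $\hbar>0$. We show that the spectral determinant has a meromorphic continuation in the logarithms $m_j$ of the boundary parameters (Theorem~\ref{thm:cont}). Its shifts by $2\pi\ii$ satisfy the Hirota--Miwa equation \cite{Miwa}, together with a quasi-periodicity which is explicit in $\tq$ and $e^{2\pi m_j/\hbar}$ (Theorem~\ref{thm:main}). For the $q$-Heun equation we obtain a solution of equation~\eqref{eq:PVI} with the base $\tq$ (Theorem~\ref{thm:PVI}). We also obtain equation~\eqref{eq:BGT} (Theorem~\ref{thm:F0}).

No formula for the kernel of $O_0^{-1}$ is used. The shift $m_j\mapsto m_j-2\pi\ii$ does not change the operator. It changes the boundary condition at infinity in the phase plane, and it raises the index by one. The bilinear equations are then Pl\"ucker relations among asymptotic coefficients of solutions. The index argument is modelled on the theory of elliptic operators on weighted spaces \cite{LM}, the use of Pl\"ucker relations on the theory of tau functions \cite{Miwa,SW}, and the quasi-periodicity comes from Faddeev's modular double \cite{Fad}. The result may be regarded as a quantum version of Fay's identity, by which Fock \cite{Fock} solved the autonomous systems attached to polygons.

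The plan of the paper is the following. In Section~\ref{sec:QC}, we recall quantum curves and fix the function spaces. In Section~\ref{sec:Fred}, we prove the Fredholm property and compute the change of the index. In Section~\ref{sec:bil}, we continue the spectral determinant and derive the bilinear equations. In Sections~\ref{sec:PVI} and~\ref{sec:F0}, we apply them to the $q$-Heun equation and to local $\mathbb{P}^1\times\mathbb{P}^1$. Section~\ref{sec:CR} contains concluding remarks.

\section{Quantum curve and spectral determinant}\label{sec:QC}

We fix $\hbar>0$ and write $\tq^{\,c}=e^{4\pi^2\ii c/\hbar}$. Let $\cH_\infty$ be the space of entire functions $\psi$ such that $e^{A|x|}\psi(x)$ is bounded on $|\im x|\le A$ for every $A>0$, and let $\cH_{-\infty}$ be its dual. For $v\in\C^2$, the Weyl operator $W(v)=e^{v_1x+v_2\hat p}$ acts on both spaces by
\[
(W(v)\psi)(x)=e^{v_1x-\ii\hbar v_1v_2/2}\,\psi(x-\ii\hbar v_2).
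\]
We have
\begin{equation}
W(v)W(w)=e^{\ii\hbar(v_1w_2-v_2w_1)/2}\,W(v+w),\qquad W(v/2)W(w)W(v/2)=W(v+w).\label{eq:Weyl}
\end{equation}

Let $\Delta$ be a convex lattice polygon with the origin in its interior. We number its edges counterclockwise by $\alpha\in\{1,\dots,r\}$, read cyclically. The edge $\alpha$ starts at the vertex $v^\alpha$ and has the primitive direction $\epsilon_\alpha$. Its outward normal is $n_\alpha=(\epsilon_{\alpha,2},-\epsilon_{\alpha,1})$, and we set $d_\alpha=v^\alpha\cdot n_\alpha$. Let $N$ be the number of lattice points on the boundary. We divide $\{1,\dots,N\}$ into consecutive blocks $I_1,\dots,I_r$, where $|I_\alpha|$ is the lattice length of the edge $\alpha$. For $j\in I_\alpha$ we write $\epsilon_j=\epsilon_\alpha$, $n_j=n_\alpha$, and so on.

\begin{Definition}[quantum curve, \cite{GHM,CGM}]
Let $m\in\C^N$ satisfy $\sum_jm_j\in2\pi\ii\Z$. We define the coefficients $c_v$ at the boundary lattice points by $c_{v^1}=1$ and
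\[
\varphi_\alpha(Y):=\sum_{k=0}^{|I_\alpha|}c_{v^\alpha+k\epsilon_\alpha}Y^k=c_{v^\alpha}\prod_{j\in I_\alpha}\big(1+e^{-m_j}Y\big).
\]
Let $\kappa=(\kappa_v)$ be a tuple of complex numbers indexed by the interior lattice points. We set
\[
O_0=\sum_{v\in\partial\Delta\cap\Z^2}c_vW(v),\qquad O=O_0+\sum_{v}\kappa_vW(v).
\]
\end{Definition}

The operator $O$ depends on each $m_j$ only modulo $2\pi\ii$. Set $\hat y_\alpha=\epsilon_\alpha\cdot(x,\hat p)$. By equation~\eqref{eq:Weyl}, the sum of the terms of $O$ on the edge $\alpha$ is
\begin{equation}
O^\alpha=W(v^\alpha/2)\,\varphi_\alpha\big(e^{\hat y_\alpha}\big)\,W(v^\alpha/2).\label{eq:edge}
\end{equation}
We call the zeros $\zeta=m_j+(2a+1)\pi\ii$ ($j\in I_\alpha$, $a\in\Z$) of $\varphi_\alpha(e^\zeta)$ the indicial roots of the edge $\alpha$.

We measure decay in the phase plane by the coherent states
\[
\phi_u(x)=(\pi\hbar)^{-1/4}\exp\Big({-}\frac{(x-u_1)^2}{2\hbar}+\frac{\ii u_2(x-u_1/2)}{\hbar}\Big),\qquad u\in\R^2.
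\]
The function $\cB\psi(u)=\langle\phi_u,\psi\rangle$ satisfies, for $v\in\R^2$,
\begin{gather}
\psi=\int\cB\psi(u)\,\phi_u\,\frac{\mathrm{d}u}{2\pi\hbar},\qquad|\langle\phi_u,\phi_{u'}\rangle|=e^{-|u-u'|^2/4\hbar},\label{eq:repr}\\
|\cB(W(v)\psi)(u)|=e^{v\cdot u+\hbar|v|^2/2}\,|\cB\psi(u+\hbar v)|.\label{eq:shift}
\end{gather}
For a Lipschitz function $h$ on $\R^2$ we set $\cH_h=\{\psi\in\cH_{-\infty}\mid e^h\cB\psi\in L^2(\R^2)\}$. These are the modulation spaces with exponential weights (see \cite[Chapter 11]{Gr}). We use the following standard properties, in which a vector $v$ is identified with the function $u\mapsto v\cdot u$.

\begin{enumerate}
\item[(H1)] The $\cH_h$ are Hilbert spaces with intersection $\cH_\infty$ and union $\cH_{-\infty}$. The space $\cH_\infty$ is dense in $\cH_h$, the dual of $\cH_h$ is $\cH_{-h}$, and $\cH_0=L^2(\R)$.
\item[(H2)] For $v\in\R^2$, $W(v)\colon\cH_{h+v}\to\cH_h$ is an isomorphism. This is equation~\eqref{eq:shift}.
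\item[(H3)] A rotation of $(x,\hat p)$ is implemented by a unitary operator which rotates $|\cB\psi|$. If $h$ depends only on $u_1$, then $\cH_h=L^2(\R,e^{2h(x)}\mathrm{d}x)$ with an equivalent norm, by the Plancherel formula in $u_2$.
\item[(H4)] If $H-h\ge c|u|$ with $c>0$, then the inclusion $\cH_H\to\cH_h$ is of trace class. Indeed, it is Hilbert--Schmidt by equation~\eqref{eq:repr}, and it factors through $\cH_{(h+H)/2}$.
\end{enumerate}

By a weight we mean a continuous function $h$ which is linear on each cone spanned by $n_\alpha$ and $n_{\alpha+1}$. It is determined by the values $h(n_\alpha)$, which are arbitrary. The support function $h_\Delta(u)=\max_{v\in\Delta}v\cdot u$ is a weight, and we set
\[
h^\pm=h\pm h_\Delta/2.
\]
By (H2) and (H4), $O\colon\cH_{h^+}\to\cH_{h^-}$ is bounded and $O-O_0$ is of trace class.

Assume that $m$ is real. Then all $c_v$ are positive, and the form $\langle\psi,O_0\psi\rangle=\sum c_v\|W(v/2)\psi\|^2$ is equivalent to the square of the norm of $\cH_{h_\Delta/2}$. Hence $O_0\colon\cH_{h_\Delta/2}\to\cH_{-h_\Delta/2}$ is invertible. The restriction $\rho$ of its inverse to $L^2(\R)$ is the inverse of the Friedrichs extension of $O_0$.

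\begin{Definition}[spectral determinant, \cite{GHM,CGM}]\label{def:Xi}
For real $m$ with $\sum_jm_j=0$, we set
\[
\Xi(m,\kappa)=\det\nolimits_{L^2(\R)}\Big(1+\sum_v\kappa_v\,\rho^{1/2}W(v)\rho^{1/2}\Big)=\det\nolimits_{\cH_{-h_\Delta/2}}\big(OO_0^{-1}\big).
\]
\end{Definition}

The two determinants agree because $\rho^{1/2}$ extends to an isomorphism $\cH_{-h_\Delta/2}\to L^2(\R)$. If the origin is the only interior lattice point, then $\Xi=\det(1+\kappa\rho)$.

\section{Fredholm property and index}\label{sec:Fred}

We localize the spaces in the directions of the phase plane, as is done for the global wave front set \cite{Hor}. Let $h$ be a Lipschitz function, positively homogeneous of degree one, and let $\omega\in\R^2\setminus\{0\}$. We write $\psi\in\cH_h(\omega)$ if $e^h\cB\psi$ is square integrable on some open cone containing $\omega$. Let $\cH_\infty(\omega)$ be the intersection of these spaces. Then $\psi\in\cH_h$ if and only if $\psi\in\cH_h(\omega)$ for all $\omega$. Moreover $\cH_H(\omega)\subset\cH_h(\omega)$ if $H(\omega)>h(\omega)$, and (H2) holds at each $\omega$.

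Let $S_\alpha$ be the closed sector around $n_\alpha$ bounded by the rays through $n_{\alpha-1}+n_\alpha$ and $n_\alpha+n_{\alpha+1}$. These sectors cover the plane, and $-n_\alpha\notin S_\alpha$. Set
\[
\chi_\alpha\psi=\int_{S_\alpha}\cB\psi(u)\,\phi_u\,\frac{\mathrm{d}u}{2\pi\hbar}.
\]
By equation~\eqref{eq:repr}, $|\cB\chi_\alpha\psi|$ is bounded by the convolution of a Gaussian with the restriction of $|\cB\psi|$ to $S_\alpha$. The same holds for $\psi-\chi_\alpha\psi$ and the complement of $S_\alpha$. Hence $\chi_\alpha$ preserves each $\cH_h(\omega)$, and
\begin{equation}
\chi_\alpha\psi\in\cH_\infty(\omega)\quad(\omega\notin S_\alpha),\qquad\psi-\chi_\alpha\psi\in\cH_\infty(\omega)\quad(\omega\text{ interior to }S_\alpha).\label{eq:cut}
\end{equation}

We fix an edge and omit $\alpha$ from $\epsilon$, $n$, $d$, $\hat y$, $\varphi$ and $\chi$. Choose $\epsilon'\in\Z^2$ with $\epsilon'\cdot n=1$. By (H3) we may pass to a rotated picture in which $\hat y=|\epsilon|x$ and $n=(0,-|\epsilon|)$. Let $\delta_0$ be the Dirac mass at the origin in this picture, and set $\delta_\eta=W(\ii\eta\epsilon'/\hbar)\delta_0$ for $\eta\in\C$. It is a non-zero multiple of the Dirac mass at $\hat y=\eta$, and equation~\eqref{eq:Weyl} gives
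\begin{equation}
W(A\epsilon+B\epsilon')\,\delta_\eta=e^{A(\eta-\ii\hbar B/2)}\,\delta_{\eta-\ii\hbar B}.\label{eq:Wdelta}
\end{equation}
We write $\delta^\pm_\zeta=\delta_{\zeta\pm\ii\hbar d/2}$, or $\delta^\pm_{\alpha,\zeta}$ if the edge has to be specified. For a lattice point $v$ of $\Delta$ we have
\begin{equation}
W(v)\,\delta_\zeta^+=f_v(\zeta)\,\delta^-_{\zeta+\ii\hbar(d-v\cdot n)},\qquad O^\alpha\delta^+_\zeta=f_{v^\alpha}(\zeta)\,\varphi(e^\zeta)\,\delta^-_\zeta,\label{eq:Odelta}
\end{equation}
where $f_v$ is an entire function without zeros. Note that $d-v\cdot n$ is a positive integer if $v$ is not on the edge.

\begin{Lemma}\label{lem:delta}
\begin{enumerate}
\item[$(i)$] Let $g$ be a finite linear combination of derivatives $\partial_\zeta^k\delta^\pm_\zeta$, with a fixed sign. Then $g\in\cH_\infty(\omega)$ for $\omega\notin\R n$, and $W(v)\chi g-\chi W(v)g\in\cH_\infty$ for $v\in\R^2$. For a weight $h$, the conditions $g\in\cH_{h^\pm}(n)$ and $\chi g\in\cH_{h^\pm}$ are both equivalent to the inequality $\im\zeta>\hbar h(n)$ for all $\zeta$ occurring in $g$.
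\item[$(ii)$] The kernel of $O^\alpha$ in $\cH_{-\infty}$ is spanned by the $\partial_\zeta^k\delta^+_\zeta$, where $\zeta$ is an indicial root and $k$ is less than its multiplicity.
\end{enumerate}
\end{Lemma}

\begin{proof}
In the rotated picture, $|\cB\delta_\eta(u)|$ is a constant multiple of
\[
\exp\big({-}(u_1-\operatorname{Re}\eta/|\epsilon|)^2/2\hbar+u_2\im\eta/(\hbar|\epsilon|)\big),
\]
and derivatives in $\eta$ add polynomial factors. Hence $g\in\cH_\infty(\omega)$ for $\omega\notin\R n$, and the inequality implies $g\in\cH_{h^\pm}(n)$. For a single $\delta^\pm_\zeta$ the inequality is also necessary. The space $\cH_{h^\pm}(n)$ is stable under the operators $e^{\ii c\hat y}$, $c\in\R$, which translate $|\cB\psi|$. So if it contains $g$, it contains $\delta^\pm_\zeta$ for each $\zeta$ occurring in $g$. The assertions on $\chi$ follow from equation~\eqref{eq:cut} at $\omega=\pm n$. This proves $(i)$.

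By equations~\eqref{eq:edge} and \eqref{eq:Wdelta}, it remains to solve $\varphi(e^{\hat y})g=0$ in the rotated picture. The functional $g$ belongs to some $\cH_{-A|u|}$. Suppose that $f\in\cH_\infty$ vanishes, with multiplicities, at the finitely many zeros of $\varphi(e^{\hat y})$ in a horizontal strip. Then $f/\varphi$ is holomorphic in the strip and decays faster than any exponential. If the strip is wide enough in terms of $A$ and $\varphi$, then (H2) shows that $f/\varphi$ lies in a space on which $g$ and $\varphi g$ are continuous. Hence $g(f)=(\varphi g)(f/\varphi)=0$. Therefore $g$ is a combination of the corresponding Dirac masses and their derivatives.
\end{proof}

We call a weight $h$ non-critical if, for each $\alpha$, the line $\im\zeta=\hbar h(n_\alpha)$ contains no indicial root of the edge $\alpha$.

\begin{Proposition}\label{prop:asym}
Let $h\le H$ be weights such that $H$ is non-critical and $H(n_\alpha)-h(n_\alpha)<1/2$ for all $\alpha$. Then the space
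\[
\mathcal{E}=\{\psi\in\cH_{h^+}\mid O\psi\in\cH_{H^-}\}
\]
is the direct sum of $\cH_{H^+}$ and the lines spanned by $\chi_\alpha\partial_\zeta^k\delta^+_{\alpha,\zeta}$. Here $\zeta$ runs over the indicial roots with $\hbar h(n_\alpha)<\im\zeta<\hbar H(n_\alpha)$, and $k$ is less than the multiplicity of $\zeta$.
\end{Proposition}

\begin{proof}
A non-zero $\omega\in S_\alpha$ is written as $an_\alpha+bn_{\alpha\pm1}$ with $a\ge b\ge0$. For a lattice point $v$ of $\Delta$ which is not on the edge $\alpha$, we have $h_\Delta(\omega)-v\cdot\omega\ge a>(H-h)(\omega)$. Hence
\begin{equation}
W(v)\cH_{h^+}\subset\cH_{H^-}(\omega)\qquad\text{for such $v$ and $\omega$}.\label{eq:gap}
\end{equation}
Together with Lemma~\ref{lem:delta}, this shows that the listed vectors belong to $\mathcal{E}$ and are independent modulo $\cH_{H^+}$.

Let $\psi\in\mathcal{E}$. At $\omega=n_\alpha+n_{\alpha+1}$, equation~\eqref{eq:gap} applies to all $v$ except the vertex $v^{\alpha+1}$. Therefore $W(v^{\alpha+1})\psi\in\cH_{H^-}(\omega)$. Since $h_\Delta$ equals $v^{\alpha+1}$ near $\omega$, we obtain
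\begin{equation}
\psi\in\cH_{H^+}(n_\alpha+n_{\alpha+1})\qquad\text{for all }\alpha.\label{eq:vertex}
\end{equation}

Fix $\alpha$ and set $f=O^\alpha\chi_\alpha\psi$. We have $f\in\cH_{H^-}(\omega)$ for all $\omega\in S_\alpha$. In the interior this follows from equations~\eqref{eq:cut} and \eqref{eq:gap}, and on the boundary from equation~\eqref{eq:vertex}. Outside $S_\alpha$ we have $f\in\cH_\infty(\omega)$. Let $K^\pm$ be the continuous function which agrees with $H^\pm$ near $S_\alpha$ and is linear on the two half-planes bounded by $\R n$. Then $f\in\cH_{K^-}$.

We show that $O^\alpha\colon\cH_{K^+}\to\cH_{K^-}$ is bijective. Take $w\in\R^2$ with $w\cdot n=H(n)$. Then
\[
K^\pm(u)=(w\pm v^\alpha/2)\cdot u+b^\pm(\epsilon\cdot u),\qquad b^+(\eta)-b^-(\eta)=|I_\alpha|\max(0,\eta),
\]
with piecewise linear functions $b^\pm$. By (H2) and (H3), $W(w\pm v^\alpha/2)$ identifies $\cH_{K^\pm}$ with the space $L^2(e^{2b^\pm(\eta)}\mathrm{d}\eta)$ in the spectral variable $\eta$ of $\hat y$. Under these identifications, $O^\alpha$ becomes a non-zero constant times
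\[
W(w)\,\varphi(e^{\hat y})\,W(-w)=\varphi\big(e^{\hat y+\ii\hbar H(n)}\big).
\]
Since $H$ is non-critical, the modulus of this multiplier lies between two positive multiples of $e^{b^+-b^-}$. The bijectivity follows.

Thus $\chi_\alpha\psi=g_0+g$ with $g_0\in\cH_{K^+}$ and $O^\alpha g=0$. Since $g\in\cH_{h^+}(n)$, Lemma~\ref{lem:delta} shows that $g$ involves only indicial roots with $\im\zeta>\hbar h(n)$. Let $g_\alpha$ be the part of $g$ with $\im\zeta<\hbar H(n)$. Then $\psi-\chi_\alpha g_\alpha\in\cH_{H^+}(\omega)$ for $\omega$ interior to $S_\alpha$. Moreover $\chi_\alpha g_\alpha\in\cH_\infty(\omega)$ except in the direction $n_\alpha$. With equation~\eqref{eq:vertex} we conclude that $\psi-\sum_\alpha\chi_\alpha g_\alpha\in\cH_{H^+}$.
\end{proof}

\begin{Corollary}\label{cor:index}
If $h$ is non-critical, then $O\colon\cH_{h^+}\to\cH_{h^-}$ is a Fredholm operator. Denote its index by $\ind_h$. For non-critical weights $h\le H$, the difference $\ind_h-\ind_H$ is the number of indicial roots with $\hbar h(n_\alpha)<\im\zeta<\hbar H(n_\alpha)$, counted over all edges with multiplicities.
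\end{Corollary}

\begin{proof}
Let $H$ be non-critical. Take $h$ slightly smaller at every $n_\alpha$, so that no indicial root lies in between. Then $\mathcal{E}=\cH_{H^+}$, and the open mapping theorem gives
\[
\|\psi\|_{H^+}\le C\big(\|O\psi\|_{H^-}+\|\psi\|_{h^+}\big).
\]
The inclusion $\cH_{H^+}\to\cH_{h^+}$ is compact. Hence $O$ has a finite-dimensional kernel and a closed range. The adjoint of $O$ has the complex conjugate coefficients and acts with the weight $-H$, which is non-critical for it. So the cokernel is finite-dimensional as well.

For the second assertion we may assume that $h$ and $H$ are as in Proposition~\ref{prop:asym}. The map $O\colon\mathcal{E}\to\cH_{H^-}$ has the same kernel as $O\colon\cH_{h^+}\to\cH_{h^-}$. It also has the same cokernel, because $\cH_{H^-}$ is dense in $\cH_{h^-}$. Hence $\ind_h=\ind_H+\dim\mathcal{E}/\cH_{H^+}$.
\end{proof}

\section{Analytic continuation and bilinear equation}\label{sec:bil}

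We now attach a boundary condition to $m$ itself, and not only to its class modulo $2\pi\ii$. For each edge we define the multiset
\[
\Lambda_\alpha^+=\big\{m_j+(2a+1)\pi\ii+\ii\hbar b\bigm|j\in I_\alpha,\ a,b\in\Z_{\ge0}\big\}.
\]
Let $\Lambda^-_\alpha$ be its part with $b\ge1$. Let $J_\alpha^\pm$ be the span of the $\partial_\zeta^k\delta^\pm_{\alpha,\zeta}$, where $k$ is less than the multiplicity of $\zeta$ in $\Lambda_\alpha^\pm$. It follows from equation~\eqref{eq:Odelta} that $O^\alpha$ and the operators $W(v)$ with $v$ off the edge map $J_\alpha^+$ into $J_\alpha^-$.

We call a weight $h$ admissible for $m$ if $\hbar h(n_j)>\im m_j-\pi$ for all $j$, and no element of $\Lambda^+_\alpha$ lies on the line $\im\zeta=\hbar h(n_\alpha)$. Such a weight is non-critical. Set
\[
\cV^\pm=\cH_{h^\pm}+\sum_\alpha\chi_\alpha J_\alpha^\pm.
\]
By Lemma~\ref{lem:delta}, this is a finite-dimensional extension of $\cH_{h^\pm}$, with one new dimension for each element of $\Lambda_\alpha^\pm$ below the line. These spaces do not depend on $\kappa$. The operator $O\colon\cV^+\to\cV^-$ is Fredholm, $O-O_0$ is of trace class, and the index is
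\begin{equation}
\ind_h+\#\big\{(j,a)\bigm|a\ge0,\ \im m_j+(2a+1)\pi<\hbar h(n_j)\big\}.\label{eq:index}
\end{equation}

\begin{Theorem}\label{thm:cont}
\begin{enumerate}
\item[$(i)$] If $\sum_jm_j=-2\pi\ii k$, then $O\colon\cV^+\to\cV^-$ has index $k$. Its kernel does not depend on the admissible weight.
\item[$(ii)$] On the hyperplane $\sum_jm_j=0$, the map $O_0\colon\cV^+\to\cV^-$ is invertible outside a proper analytic subset. The determinant $\det_{\cV^-}\big(OO_0^{-1}\big)$ does not depend on the admissible weight. It is entire in $\kappa$, and it gives a meromorphic continuation of $\Xi(m,\kappa)$ to the whole hyperplane.
\end{enumerate}
\end{Theorem}

\begin{proof}
Any two admissible weights lie below a third one. So it suffices to compare admissible weights $h\le H$, and we may assume $H(n_\alpha)-h(n_\alpha)<1/2$. We indicate the weight by a subscript.

The indicial roots between the two lines have $a\ge0$. Hence the number \eqref{eq:index} is the same for $h$ and $H$, by Corollary~\ref{cor:index}. The inclusions $\cV^\pm_H\subset\cV_h^\pm$ are dense. They induce an injection of the kernels and a surjection of the cokernels. Both are bijective, since the indices agree. In particular, the invertibility of $O_0$ does not depend on the weight. The operator $O-O_0$ is of trace class even as a map $\cV_h^+\to\cV_H^-$, because $v\cdot n_\alpha\le d_\alpha-1$ for an interior point $v$. The identity $\det(1+AB)=\det(1+BA)$ then shows that the determinant does not depend on the weight.

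A weight which is admissible for $m$ is also admissible for nearby parameters. Let $Q^\pm_\alpha(\zeta)$ be the monic polynomial whose zeros are the elements of $\Lambda^\pm_\alpha$ below the line. The vectors
\[
\chi_\alpha\oint\frac{\zeta^l}{Q_\alpha^\pm(\zeta)}\,\delta^\pm_{\alpha,\zeta}\,\mathrm{d}\zeta,\qquad0\le l<\deg Q^\pm_\alpha,
\]
where the contour encloses these zeros, form a basis of a complement of $\cH_{h^\pm}$ in $\cV^\pm$. They are holomorphic in $m$, also when zeros collide. By equation~\eqref{eq:Odelta}, Lemma~\ref{lem:delta}$(i)$ and division by $Q_\alpha^-$, the operator $O$ becomes in these bases a holomorphic family of operators between fixed Hilbert spaces. Thus the index is locally constant in $m$.

For real $m$ the weight $h=0$ is admissible and $\cV^\pm=\cH_{\pm h_\Delta/2}$. There $O_0$ is invertible and the determinant is that of Definition~\ref{def:Xi}. Hence the index is zero on the hyperplane $\sum_jm_j=0$. Replacing $m_j$ by $m_j-2\pi\ii$ preserves $O$ and adds one to the number \eqref{eq:index}, for a weight admissible for both parameters. This proves $(i)$.

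Near a given point of the hyperplane, choose an operator $F$ of finite rank such that $O_0+F$ is invertible. The functions $\det\big(O(O_0+F)^{-1}\big)$ and $\det\big(O_0(O_0+F)^{-1}\big)$ are holomorphic. The latter vanishes exactly where $O_0$ is not invertible, and their quotient is $\det\big(OO_0^{-1}\big)$. The hyperplane is connected and contains real points, so we obtain $(ii)$.
\end{proof}

Let $e_1,\dots,e_N$ be the standard basis of $\Z^N$. We write $\deg\lambda=\sum_j\lambda_j$ and $e_I=\sum_{j\in I}e_j$. We say that a point $m$ with $\sum_jm_j=0$ is generic if the following two conditions hold.
\begin{enumerate}
\item[(G1)] $m_j-m_k\notin2\pi\ii\Z+\ii\hbar\Z$ for distinct $j$, $k$ in the same block.
\item[(G2)] $O_0\colon\cV^+\to\cV^-$ is invertible for the parameter $m-2\pi\ii\nu$, whenever $\nu\in\Z^N$ and $\deg\nu=0$.
\end{enumerate}
They exclude countably many proper analytic subsets. In particular, almost every real $m$ is generic.

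Fix a generic $m$. Let $\cV^\pm_\lambda$ be the spaces for the parameter $m-2\pi\ii\lambda$, and set $\Xi_\nu(\kappa)=\Xi(m-2\pi\ii\nu,\kappa)$. Each argument below involves finitely many $\lambda$, and we take one weight admissible for all of them. The number
\[
\zeta_j=m_j-2\pi\ii\lambda_j+\pi\ii
\]
occurs once in the multiset $\Lambda^+_\alpha$ of $\lambda$, where $j\in I_\alpha$. For $\psi\in\cV_\lambda^+$, let $L_j(\psi)$ be the coefficient of $\chi_\alpha\delta^+_{\alpha,\zeta_j}$ in $\psi$. The functional $L_j$ vanishes on $\cV^+_{\lambda-e_j}$. For $k\ne j$, it restricts to the functional $L_j$ of $\cV^+_{\lambda-e_k}$.

\begin{Proposition}\label{prop:Cramer}
\begin{enumerate}
\item[$(i)$] A solution $\psi\in\cV_\lambda^+$ of $O\psi=0$ belongs to $\cV^+_{\lambda-e_j}$ if and only if $L_j(\psi)=0$.
\item[$(ii)$] Let $\deg\lambda=k\in\{1,2\}$, and let $\kappa$ be close to $0$. Then the kernel of $O$ in $\cV_\lambda^+$ has dimension $k$. For a $k$-element set $I$, let $M_I(\kappa)$ be the determinant of $(L_j)_{j\in I}$ on a basis of this kernel. Then $M_I(\kappa)\ne0$, and for any two such sets
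\begin{equation}
\frac{M_I(\kappa)}{M_J(\kappa)}=\frac{M_I(0)}{M_J(0)}\cdot\frac{\Xi_{\lambda-e_I}(\kappa)}{\Xi_{\lambda-e_J}(\kappa)}.\label{eq:Cramer}
\end{equation}
\end{enumerate}
\end{Proposition}

\begin{proof}
For any set $I$, consider the map
\[
T_I(\kappa)=\big(O,(L_j)_{j\in I}\big)\colon\cV_\lambda^+\to\cV^-_\lambda\oplus\C^I.
\]
It sends $\cV^+_{\lambda-e_I}$ to $\cV^-_{\lambda-e_I}$, and we examine the map induced on the quotients. The quotient $\cV^\pm_\lambda/\cV^\pm_{\lambda-e_I}$ has one basis vector for each point $\zeta_j+\ii\hbar b$ below the line, where $j\in I$, and $b\ge0$ for the upper sign and $b\ge1$ for the lower sign. This vector is the highest derivative of $\delta^\pm$ allowed at that point. The points are distinct by (G1).

The vector with $b=0$ is killed by $O^\alpha$, and $L_j$ takes the value $1$ on it. For $b\ge1$, the order of vanishing of $\varphi_\alpha(e^\zeta)$ at $\zeta_j+\ii\hbar b$ is $1$ if $\hbar b\in2\pi\Z$ and $0$ otherwise, again by (G1). This is exactly the difference of the multiplicities of the point in $\Lambda^+_\alpha$ and $\Lambda^-_\alpha$. By equation~\eqref{eq:Odelta}, $O^\alpha$ therefore maps the basis vector to a non-zero multiple of the corresponding one. All terms of $O-O^\alpha$ increase $b$. Hence the induced map is triangular, and its diagonal entries are non-zero and independent of $\kappa$. The case $I=\{j\}$ gives $(i)$.

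In the situation of $(ii)$, it follows from (G2) that $T_I(\kappa)$ is invertible for small $\kappa$, and that
\[
\det\big(T_I(\kappa)T_I(0)^{-1}\big)=\Xi_{\lambda-e_I}(\kappa).
\]
The invertibility gives the dimension of the kernel and $M_I(\kappa)\ne0$. The operator $T_I(\kappa)T_J(\kappa)^{-1}$ is block triangular and induces the identity on $\cV_\lambda^-$. Its determinant is $M_I(\kappa)/M_J(\kappa)$. We compute $\det\big(T_I(\kappa)T_J(0)^{-1}\big)$ once through $T_I(0)$ and once through $T_J(\kappa)$, and we obtain equation~\eqref{eq:Cramer}.
\end{proof}

We turn to the modular dual operators $\widetilde W(w)=W(2\pi w/\hbar)$, $w\in\Z^2$. They commute with $O$ by equation~\eqref{eq:Weyl}. Write $w=A_j\epsilon_j+B_j\epsilon'_j$, so that $B_j=w\cdot n_j$, and set $\mathbf{B}=(B_1,\dots,B_N)$. We have $\deg\mathbf{B}=0$, since the boundary of $\Delta$ is closed. Equation~\eqref{eq:Wdelta} gives
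\begin{equation}
\widetilde W(w)\,\delta_\eta=e^{2\pi A_j(\eta-\pi\ii B_j)/\hbar}\,\delta_{\eta-2\pi\ii B_j}\label{eq:dual}
\end{equation}
on the edge of $j$. By (H2) and Lemma~\ref{lem:delta}$(i)$, $\widetilde W(w)$ maps $\cV_\lambda^\pm$ with the weight $h$ isomorphically onto $\cV^\pm_{\lambda+\mathbf{B}}$ with the weight $h-2\pi w/\hbar$. We set
\begin{equation}
\tm_j=e^{2\pi m_j/\hbar},\qquad\gamma_j(w,\mu)=(-1)^{A_jd_j+B_1+\dots+B_{j-1}}\;\tm_j^{A_j}\;\tq^{\,A_j(1-B_j-2\mu_j)/2}\qquad(\mu\in\Z^N).\label{eq:gamma}
\end{equation}
We can now state the main theorem.

\begin{Theorem}\label{thm:main}
Let $m$ be generic. There exist non-zero constants $Z_\nu$ $(\nu\in\Z^N$, $\deg\nu=0)$, independent of $\kappa$, such that the entire functions
\[
\tau_\nu(\kappa)=Z_\nu\,\Xi(m-2\pi\ii\nu,\kappa)
\]
have the following properties.
\begin{enumerate}
\item[$(i)$] For $\deg\lambda=2$ and $i<j<k<l$, they satisfy the Hirota--Miwa equation
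\begin{equation}
\tau_{\lambda-e_i-e_k}\,\tau_{\lambda-e_j-e_l}=\tau_{\lambda-e_i-e_j}\,\tau_{\lambda-e_k-e_l}+\tau_{\lambda-e_i-e_l}\,\tau_{\lambda-e_j-e_k}.\label{eq:HM}
\end{equation}
\item[$(ii)$] For $w\in\Z^2$, the ratio $C_w(\nu)=\tau_{\nu+\mathbf{B}}/\tau_\nu$ is independent of $\kappa$, and
\begin{equation}
\frac{C_w(\mu-e_j)}{C_w(\mu-e_k)}=\frac{\gamma_j(w,\mu)}{\gamma_k(w,\mu)}\qquad(\deg\mu=1).\label{eq:quasi}
\end{equation}
\end{enumerate}
\end{Theorem}

\begin{proof}
Set $\sigma_j(\lambda)=(-1)^{\lambda_1+\dots+\lambda_{j-1}}$. For $\deg\mu=1$, let $\psi_\mu$ span the kernel of $O_0$ in $\cV^+_\mu$. We look for constants satisfying
\begin{equation}
\frac{Z_{\mu-e_j}}{Z_{\mu-e_k}}=\frac{\sigma_j(\mu)L_j(\psi_\mu)}{\sigma_k(\mu)L_k(\psi_\mu)}.\label{eq:Z}
\end{equation}
The right-hand side is finite and non-zero by Proposition~\ref{prop:Cramer}. It prescribes a ratio on each edge of the graph of the root lattice $\{\deg\nu=0\}$, in which $\nu$ is joined to $\nu+e_j-e_k$. The loops of this graph are generated by triangles, since all two-dimensional faces of the tessellation of $\{\deg=0\}$ by hypersimplices are triangles. For a triangle $\{\mu-e_j,\mu-e_k,\mu-e_l\}$ the product of the ratios is clearly $1$. The other triangles have vertices of the form $\lambda-e_j-e_k$ with a fixed $\lambda$ of degree $2$.

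For such a $\lambda$, let $\psi$, $\psi'$ be a basis of the kernel of $O_0$ in $\cV_\lambda^+$, and set $M_{jk}=L_j(\psi)L_k(\psi')-L_k(\psi)L_j(\psi')$. By Proposition~\ref{prop:Cramer}$(i)$ we may take $\psi_{\lambda-e_k}=L_k(\psi')\psi-L_k(\psi)\psi'$. Then $L_j(\psi_{\lambda-e_k})=M_{jk}$ for $j\ne k$. Define
\[
z_{jk}=z_{kj}=\sigma_j(\lambda)\sigma_k(\lambda)M_{jk}\qquad(j<k).
\]
We have $\sigma_j(\lambda-e_k)=\sigma_j(\lambda)$ for $j<k$ and $\sigma_j(\lambda-e_k)=-\sigma_j(\lambda)$ for $j>k$. Hence $\sigma_j(\lambda-e_k)M_{jk}=\sigma_k(\lambda)z_{jk}$ for all $j\neq k$. So the ratio prescribed for $Z_{\lambda-e_k-e_j}/Z_{\lambda-e_k-e_l}$ is $z_{jk}/z_{lk}$, and the product along these triangles is also $1$. Thus the constants $Z_\nu$ exist, and $Z_{\lambda-e_j-e_k}$ is proportional to $z_{jk}$ for fixed $\lambda$.

Combining this with equation~\eqref{eq:Cramer}, we obtain for small $\kappa$
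\begin{equation}
\tau_{\lambda-e_j-e_k}(\kappa)=c(\lambda,\kappa)\,\sigma_j(\lambda)\sigma_k(\lambda)\,M_{\{j,k\}}(\kappa)\qquad(j<k),\label{eq:tauM}
\end{equation}
where $c(\lambda,\kappa)$ does not depend on $j$ and $k$. The minors of a $2\times N$ matrix satisfy $M_{ik}M_{jl}=M_{ij}M_{kl}+M_{il}M_{jk}$, and the three products receive the same sign. Hence equation~\eqref{eq:HM} holds for small $\kappa$, and therefore for all $\kappa$.

Since $\widetilde W(w)$ commutes with $O$ and $O_0$, we have $\Xi_{\nu+\mathbf{B}}=\Xi_\nu$. So $C_w(\nu)=Z_{\nu+\mathbf{B}}/Z_\nu$. We may take $\psi_{\mu+\mathbf{B}}=\widetilde W(w)\psi_\mu$. Equation~\eqref{eq:dual} with $\eta=m_j-2\pi\ii\mu_j+\pi\ii+\ii\hbar d_j/2$ gives
\[
\sigma_j(\mu+\mathbf{B})\,L_j(\psi_{\mu+\mathbf{B}})=\gamma_j(w,\mu)\,\sigma_j(\mu)\,L_j(\psi_\mu).
\]
Now equation~\eqref{eq:quasi} follows from equation~\eqref{eq:Z}.
\end{proof}

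\section{$q$-Heun equation and $q$-Painlev\'e VI equation}\label{sec:PVI}

Let $\Delta=[-1,1]^2$ and $v^1=(1,-1)$. The edges $1,2,3,4$ are the right, top, left and bottom sides. We have $N=8$, $I_\alpha=\{2\alpha-1,2\alpha\}$ and $d_\alpha=1$, and we take $\epsilon'_\alpha=n_\alpha$. Set $X=e^x$, $q=e^{\ii\hbar}$ and $g(X)=\psi(x)$. Then $O\psi=0$ is the $q$-Heun equation~\eqref{eq:Heun}, up to a constant gauge factor in $g(q^{\pm1}X)$, with
\[
\{h_1,h_2\}=\{-e^{-m_3},-e^{-m_4}\},\qquad\{l_1,l_2\}=\{-e^{m_7},-e^{m_8}\}.
\]
The parameters $m_1,m_2,m_5,m_6$ give the exponents at $X=\infty$ and $X=0$, and $\kappa$ is proportional to the accessory parameter. The gauge factor is removed by multiplying $g$ by a power of $X$.

We restrict the functions of Theorem~\ref{thm:main} to a lattice of rank four. In this section $e_1,\dots,e_4$ is the basis of $\Z^4$. For $\nu\in\Z^4$, we write $\tau_\nu$ for the function attached to the point of $\Z^8$ whose entries in the block $I_\alpha$ are $(\lceil\nu_\alpha/2\rceil,\lfloor\nu_\alpha/2\rfloor)$. Lowering $\nu_\alpha$ by one lowers the entry $2\alpha-1$ if $\nu_\alpha$ is odd, and the entry $2\alpha$ if $\nu_\alpha$ is even. Hence equation~\eqref{eq:HM} holds on $\Z^4$ with $(i,j,k,l)=(1,2,3,4)$. For $\deg\lambda=2$ we set
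\begin{equation}
Y_\lambda=\frac{\tau_{\lambda-e_1-e_4}\tau_{\lambda-e_2-e_3}}{\tau_{\lambda-e_1-e_2}\tau_{\lambda-e_3-e_4}},\qquad\text{so that}\qquad1+Y_\lambda=\frac{\tau_{\lambda-e_1-e_3}\tau_{\lambda-e_2-e_4}}{\tau_{\lambda-e_1-e_2}\tau_{\lambda-e_3-e_4}}.\label{eq:Y}
\end{equation}
Fix $\nu$ of degree $0$ and write $Y_{\alpha\beta}=Y_{\nu+e_\alpha+e_\beta}$. Substituting equation~\eqref{eq:Y}, we find
\begin{equation}
Y_{13}Y_{24}=\frac{(1+Y_{14})(1+Y_{23})}{(1+1/Y_{12})(1+1/Y_{34})}.\label{eq:Ysys}
\end{equation}

Next we use the quasi-periodicity. Set
\[
\xi_{\alpha,k}=-\tm_{2\alpha-1}\,\tq^{\,-k/2}\quad(k\text{ odd}),\qquad\xi_{\alpha,k}=-\tm_{2\alpha}\,\tq^{\,(1-k)/2}\quad(k\text{ even}).
\]
Then $\xi_{\alpha,k+2}=\tq^{\,-1}\xi_{\alpha,k}$, and $\prod_\alpha\xi_{\alpha,\nu_\alpha}\xi_{\alpha,\nu_\alpha+1}=1$ for $\deg\nu=0$. The vector $w=(1,0)$ shifts $\nu$ by $2e_1-2e_3$. By equation~\eqref{eq:gamma}, its factors on the edges $2$ and $4$ are $1/\xi_{2,\mu_2}$ and $\xi_{4,\mu_4}$. The vector $w=(0,1)$ shifts $\nu$ by $2e_2-2e_4$, and its factors on the edges $1$ and $3$ are $\xi_{1,\mu_1}$ and $1/\xi_{3,\mu_3}$. Hence equation~\eqref{eq:quasi} gives
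\begin{equation}
\begin{split}
Y_\lambda Y_{\lambda+e_1-e_3}&=\frac{C_{(1,0)}(\lambda-e_1-e_2)}{C_{(1,0)}(\lambda-e_1-e_4)}=\frac1{\xi_{2,\lambda_2}\xi_{4,\lambda_4}},\\
Y_\lambda Y_{\lambda+e_2-e_4}&=\frac{C_{(0,1)}(\lambda-e_1-e_2)}{C_{(0,1)}(\lambda-e_2-e_3)}=\xi_{1,\lambda_1}\xi_{3,\lambda_3}.
\end{split}\label{eq:Yper}
\end{equation}
For $n\in\Z$ and $\nu=n(e_1-e_2)$, we define
\begin{equation}
V_n=-\frac1{Y_{\nu+e_1+e_4}}=-\frac{\tau_{\nu+e_1-e_3}\,\tau_{\nu-e_2+e_4}}{\tau_\nu\,\tau_{\nu+e_1-e_2-e_3+e_4}}.\label{eq:V}
\end{equation}

\begin{Theorem}\label{thm:PVI}
Let $m$ be generic, and set $y_k=V_{2k}$, $z_k=V_{2k-1}$. These meromorphic functions of the accessory parameter $\kappa$ satisfy the $q$-Painlev\'e VI equation~\eqref{eq:PVI} with the base $\tq$. Here $t=\tq^{\,k}$, the bar stands for $k\mapsto k+1$, and
\begin{alignat*}{4}
a_1&=\frac1{\tm_1\tm_6},&\qquad a_2&=\tm_4\tm_7,&\qquad a_3&=1,&\qquad a_4&=\tm_2\tm_4\tm_5\tm_7,\\
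b_1&=\frac1{\tm_2\tm_6},&b_2&=\tm_3\tm_7,&b_3&=1,&b_4&=\tq^{\,-1}\tm_1\tm_3\tm_5\tm_7.
\end{alignat*}
\end{Theorem}

\begin{proof}
Let $\nu=n(e_1-e_2)$, and write $\xi_\alpha=\xi_{\alpha,\nu_\alpha}$ and $\xi'_\alpha=\xi_{\alpha,\nu_\alpha+1}$. The number $R_n=\xi_1\xi_2\xi'_3\xi'_4$ depends only on the parity of $n$, and $R_{n+1}=\tq/(\xi_1\xi_2\xi_3\xi_4)$. We have $Y_{14}=-1/V_n$ and $Y_{24}=-1/V_{n-1}$. Equation~\eqref{eq:Yper} gives
\[
Y_{12}Y_{14}=\xi'_1\xi_3,\qquad Y_{12}Y_{23}=\frac1{\xi'_2\xi_4},\qquad Y_{14}Y_{34}=\frac1{\xi_2\xi'_4},\qquad Y_{11}Y_{13}=\frac1{\xi_2\xi_4},\qquad-\frac{Y_{11}}{V_{n+1}}=\frac{\xi_1\xi_3}{\tq}.
\]
Therefore $Y_{23}=-R_n/V_n$ and $Y_{13}=-R_{n+1}/V_{n+1}$. Equation~\eqref{eq:Ysys} becomes
\[
\frac{V_{n+1}V_{n-1}}{R_{n+1}}=\frac{\big(V_n-1/(\xi_{1,n+1}\xi_{3,0})\big)\big(V_n-\xi_{2,-n}\xi_{4,1}\big)}{(V_n-1)(V_n-R_n)}.
\]
We have $R_0=a_4$ and $R_1=b_4$. The zeros of the numerator are $ta_1$, $ta_2$ for $n=2k$, and $tb_1$, $tb_2$ for $n=2k+1$. Thus we obtain the two equations in \eqref{eq:PVI}.
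\end{proof}

For generic real $m$, the function $\tau_0$ in the denominator of $y_0$ is a constant multiple of $\prod_n(1+\kappa/E_n)$, where the $E_n$ are the eigenvalues of the self-adjoint $q$-Heun operator. So the values of the accessory parameter which admit a bound state are exactly the zeros of this $q$-Painlev\'e VI tau function.

\section{Spectral determinant of local $\mathbb{P}^1\times\mathbb{P}^1$}\label{sec:F0}

Let $\Delta$ have the vertices $v^1=(1,0)$, $(0,1)$, $(-1,0)$ and $(0,-1)$. Then $N=4$, $d_j=1$, and
\[
O_0=e^x+e^{-m_1}e^{\hat p}+e^{-m_1-m_2}e^{-x}+e^{m_4}e^{-\hat p}.
\]
The function $D(s,\kappa)$ in the introduction is $\Xi(m,\kappa)$ at $m=(0,0,-s,s)$. By Theorem~\ref{thm:cont}, it is meromorphic in $s\in\C$. For real $m$, translations of $x$ and $\hat p$ show that
\begin{equation}
\Xi(m,\kappa)=D\big(m_2+m_4,\,e^{(m_1+m_2)/2}\kappa\big),\label{eq:XiD}
\end{equation}
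and this identity extends to complex $m$. In this case the constants in the bilinear equation can be computed.

\begin{Theorem}\label{thm:F0}
For every $\hbar>0$, the spectral determinant $D(s,\kappa)$ satisfies equation~\eqref{eq:BGT}.
\end{Theorem}

\begin{proof}
Let $m$ be generic. Set $s=m_2+m_4$ and $\kappa'=-e^{(m_1+m_2)/2}\kappa$. We apply equation~\eqref{eq:HM} with $\lambda=e_3+e_4$. By equations~\eqref{eq:tauM} and \eqref{eq:XiD}, it reads
\begin{equation}
(1+Y)\,D(s-2\pi\ii,\kappa')D(s+2\pi\ii,\kappa')=D(s,-\kappa')^2+Y\,D(s,\kappa')^2,\qquad Y=\frac{M_{14}M_{23}}{M_{12}M_{34}},\label{eq:F0Y}
\end{equation}
where the minors are taken on the kernel of $O_0$ in $\cV^+_\lambda$.

Set $G=\widetilde W(w)$ with $w=(1/2,1/2)$. By equation~\eqref{eq:Weyl}, $G$ anticommutes with $O_0$. Since $(w\cdot n_j)_j=(1,0,-1,0)$, it maps $\cV^+_{\lambda-e_1}$ onto $\cV^+_{\lambda-e_3}$. Let $\psi$ span the kernel of $O_0$ in $\cV^+_{\lambda-e_1}$. Then $L_1(\psi)=0$ and $L_3(G\psi)=0$, while $L_1(G\psi)\ne0$ by Proposition~\ref{prop:Cramer}. So $\psi$ and $G\psi$ form a basis of the kernel in $\cV^+_\lambda$.

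We have $w=-\epsilon_2/2=\epsilon_4/2$. Hence equation~\eqref{eq:dual} gives $L_j(G\psi)=g_jL_j(\psi)$ for $j=2,4$, with
\[
g_2=e^{-\pi(m_2+\pi\ii+\ii\hbar/2)/\hbar},\qquad g_4=e^{\pi(m_4-\pi\ii+\ii\hbar/2)/\hbar}.
\]
In this basis the minors are
\begin{alignat*}{2}
M_{12}&=-L_2(\psi)L_1(G\psi),&\qquad M_{34}&=g_4L_3(\psi)L_4(\psi),\\
M_{14}&=-L_4(\psi)L_1(G\psi),&M_{23}&=-g_2L_2(\psi)L_3(\psi).
\end{alignat*}
Therefore $Y=-g_2/g_4=e^{-\pi s/\hbar}$. Dividing equation~\eqref{eq:F0Y} by $Y$, we obtain equation~\eqref{eq:BGT} for a dense set of $s$, and hence as an identity of meromorphic functions.
\end{proof}

As a check, the coefficient of $\kappa$ in equation~\eqref{eq:BGT} is a relation for $T(s)=\operatorname{Tr}\rho$, namely
\[
\big(1+e^{\pi s/\hbar}\big)\big(T(s+2\pi\ii)+T(s-2\pi\ii)\big)=2\big(1-e^{\pi s/\hbar}\big)T(s).
\]
For $\hbar=2\pi$ it is satisfied by the known value $T(s)=s/\big(8\pi(e^{s/2}-1)\big)$ \cite{KMZ}.

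\section{Concluding remarks}\label{sec:CR}

We have shown that the spectral determinant of the quantum curve of any lattice polygon is a solution of the Hirota--Miwa equation, after multiplication by factors independent of the spectral parameters. For the $q$-Heun equation this gives a second link with the $q$-Painlev\'e VI equation. The link in \cite{STT1,STT} involves the base $q$ and holds for each accessory parameter. The present one involves the dual base $\tq$ and detects the eigenvalues.

The constants $Z_\nu$ are determined by equation~\eqref{eq:Z} in terms of the solutions at $\kappa=0$. We evaluated their cross-ratio in closed form only in Section~\ref{sec:F0}. We worked with the operators throughout. We have not compared our normalization with that of the matrix models in \cite{BGKNT,MN}, and we do not prove the expression of $\Xi$ by topological strings conjectured in \cite{GHM}. Theorem~\ref{thm:F0} suggests an approach to the latter for local $\mathbb{P}^1\times\mathbb{P}^1$, through the asymptotics of the solution as $s\to-\infty$.

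The polygons with one interior point correspond to $q$-Painlev\'e equations with symmetry up to $E_6^{(1)}$ \cite{BGM}. Theorem~\ref{thm:main} applies to all of them, but we carried out the reduction to a second-order equation for two polygons only. The variants of the $q$-Heun equation related to $E_7^{(1)}$ and $E_8^{(1)}$ \cite{Tak} require special coefficients on larger polygons, or operators of a more general form. It would be desirable to extend the index argument to these operators and to the Ruijsenaars--van Diejen operator.

\end{document}
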